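\documentclass[reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hmf}{hmf}
\DeclareMathOperator{\Cone}{Cone}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Hr}{\overline{H}}
\newcommand{\Cr}{\overline{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cCr}{\overline{\mathcal{C}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Kos}{\mathsf{K}}
\newcommand{\slN}{\mathfrak{sl}_N}

\begin{document}
\parindent0em
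\setlength\parskip{.1cm}
\title{On the stable range of $\mathfrak{sl}_N$-link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use changes of variables in the universal $\slN$-link homology to show that the reduced $\slN$-homology of a knot agrees with its HOMFLY-PT homology as soon as $N$ is at least the bridge number $b$. This bound is optimal for every $b$. We also show that the equivariant $\slN$-complexes of the knot, for all $N$, are base changes of one complex over a polynomial ring in $b-1$ variables, and give applications to $s$-invariants.
\end{abstract}

\maketitle

\section{Introduction}

Khovanov and Rozansky assign to a knot $K$ a bigraded $\slN$-homology $\Hr_N(K)$ for each $N\geq 1$ \cite{KR1}, and a triply graded HOMFLY-PT homology $\Hr(K)$ \cite{KR2}. Throughout, these are the reduced versions with rational coefficients. It was predicted in \cite{GSV, DGR} that the $\slN$-homologies stabilize as $N$ grows. Rasmussen \cite{Ras} proved this by constructing a spectral sequence from $\Hr(K)$ to $\Hr_N(K)$, which degenerates for large $N$.

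His theorem leaves open how large $N$ has to be. The proof compares $N$ with the range of $q$-degrees in $\Hr(K)$. The resulting bound requires knowledge of $\Hr(K)$, and it can be far from the truth: it is unbounded on two-bridge knots, for which Rasmussen showed that $N=2$ is enough. The spectral sequences have since been studied for knots with few crossings \cite{NS, CG} and for stable limits of torus knots \cite{BGHW}.

In this paper we show that the stable range is controlled by the bridge number. We write $\Hr^{i,j,J}(K)$ for the part of $\Hr(K)$ in $q$-degree $i$, $a$-degree $j$ and homological degree $J$.

\begin{theorem}\label{thm:first_main}
Let $K$ be a knot with bridge number $b$.
\begin{enumerate}
\item For every $N\geq b$ we have
\[
\Hr_N^{I,J}(K)\cong \bigoplus_{i+Nj=I}\Hr^{i,j,J}(K).
\]
\item If $K$ is the closure of a positive $n$-strand braid containing a full twist, then $b=n$, and $\dim \Hr_N(K)<\dim \Hr(K)$ for all $N<b$.
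\end{enumerate}
\end{theorem}

Part (2) applies to the torus knot $T(b,b+1)$, so the bound in (1) cannot be improved for any $b$. For $b=2$, part (1) is Rasmussen's result. For $b=3$ it says that $\mathfrak{sl}_3$-homology, which can be calculated efficiently \cite{Lew, Sch}, has the same dimension as HOMFLY-PT homology, regardless of the crossing number or braid index.

Read in the other direction, (1) is a lower bound for the bridge number: if $\dim\Hr_N(K)\neq\dim\Hr_{N+1}(K)$, then $b>N$. A bound of a different kind comes from torsion in knot Floer homology \cite{JMZ}. Himeno \cite{Him} used that bound to prove the equality $b=n$ in (2), which had been conjectured by Krishna--Morton \cite{KM}. Our argument gives another proof of this equality.

Part (1) is a consequence of a statement about the equivariant theory. The reduced equivariant $\slN$-complex $\cCr_N(K)$ is defined over $\Q[u_1,\ldots,u_{N-1}]$ and uses the potential
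\begin{equation}\label{eq:red_pot}
X^N+u_{N-1}X^{N-1}+\cdots+u_1X.
\end{equation}

\begin{theorem}\label{thm:second_main}
Let $K$ be a knot with bridge number $b$, and give $u_k$ the $q$-degree $-2k$ and the $a$-degree $2$. There is a differential on
\[
\U(K)=\Hr(K)\otimes\Q[u_1,\ldots,u_{b-1}]
\]
which is linear over the polynomial ring, vanishes modulo $(u_1,\ldots,u_{b-1})$, preserves $q$ and $a$, raises the homological degree by $1$, and has the following property. For every $N\geq 1$, the complex $\cCr_N(K)$ is chain homotopy equivalent to the base change of $\U(K)$ that sends $u_k$ to the coefficient of $X^k$ in \eqref{eq:red_pot}, graded by $q+Na$.
\end{theorem}

The complex $\U(K)$ also determines the unreduced theories, see Proposition \ref{prp:translate}. It therefore constrains the $s$-invariants of Lewark--Lobb \cite{LL}. For instance, if $K$ is concordant to a three-bridge knot, then for each $N\geq3$ all reduced $s$-invariants of $K$ together take at most two values (Corollary \ref{cor:s_inv}).

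A related change of variables appears in Sch\"utz's treatment of $\mathfrak{sl}_3$-homology \cite{Sch}, which builds on \cite[\S 3]{LL}. He shows that a substitution $X\mapsto X+\alpha$, with $\alpha$ any element of the ground ring, induces an isomorphism of cochain complexes, and uses this to remove a coefficient from the potential \cite[Prop.~3.3, Prop.~4.2]{Sch}. He then keeps the remaining coefficient as a variable, and studies how a minimal complex can depend on it \cite[Prop.~8.1]{Sch}. We use his substitution in Proposition \ref{prp:translate}. For the main theorems we enlarge the ground ring by the dots at the $2b$ points where $K$ meets a bridge sphere. Over this ring a different substitution removes all but $b$ coefficients. The two trivial tangles cannot depend on the removed coefficients because they admit no deformations, and the dots can afterwards be eliminated because they are all homotopic to the dot at the basepoint.

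For $b=N=2$ the resulting normal form is essentially the potential $xyz$ that appears in work of Kotelskiy--Watson--Zibrowius \cite{KWZ}. Homotopies between dots were used on reduced $\slN$-homology by Jaeger \cite{Jae}. The comparison with HOMFLY-PT homology in Section \ref{sec:homfly} is an equivariant form of Rasmussen's construction.

\section{Families of matrix factorizations}\label{sec:mf}

In this section all rings are polynomial rings over $\Q$ in finitely many variables of positive $q$-degree, and $\m$ is the ideal generated by the variables.

Let $w\in R$ be homogeneous of degree $2N+2$. A {\em matrix factorization} of $w$ is a $q$-graded and $\Z/2$-graded free $R$-module $X$ with an odd endomorphism $d_X$ of $q$-degree $N+1$ such that $d_X^2=w$. For two factorizations of $w$, the $R$-linear maps from $X$ to $Y$ form a $\Z/2$-graded complex. We denote its homology, taken in all $q$-degrees, by $\Hom^{\rm ev}(X,Y)\oplus\Hom^{\rm odd}(X,Y)$. We write $\hmf(R,w)$ for the homotopy category of those factorizations that are homotopy equivalent to one of finite rank. Its morphisms are the even classes of $q$-degree $0$.

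\begin{example}
The {\em Koszul factorization} $\Kos(p;p')$ of $pp'$ has an even generator $e_0$ and an odd generator $e_1$, with $de_1=pe_0$ and $de_0=p'e_1$. Its dual is $\Kos(p;-p')$ with the parity reversed.
\end{example}

\begin{definition}
A bounded cochain complex $M$ over $\hmf(R,w)$ is called {\em rigid}, if
\begin{enumerate}
\item $\Hom^{\rm odd}(M^i,M^i)=0$ for all $i$, and
\item every cochain map $M\to M[1]$ with even components, of any $q$-degree, is null-homotopic.
\end{enumerate}
\end{definition}

We need the familiar principle that a family of rigid objects is constant. It rests on the following calculation.

\begin{lemma}\label{lm:gauge}
Let $A$ be a graded $\Q$-algebra which vanishes in sufficiently negative degrees, and let $v$ be a central variable of positive degree. Assume that $d\in A[v]$ satisfies $\partial_vd=\mu d-d\mu$ for some $\mu\in A[v]$ of degree $-\deg v$. Then there is a unit $g\in A[v]$ of degree $0$ with $g^{-1}dg=d|_{v=0}$. The coefficients of $g$ lie in the subalgebra generated by the coefficients of $\mu$.
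\end{lemma}

\begin{proof}
Write $\mu=\sum\mu_nv^n$, and define $g=\sum g_nv^n$ by $g_0=1$ and $(n+1)g_{n+1}=\sum_{i+j=n}\mu_ig_j$. Then $\partial_vg=\mu g$. The degree of $g_n$ is $-n\deg v$, so $g$ is a polynomial and $g-1$ is nilpotent. Finally,
\[
\partial_v(g^{-1}dg)=g^{-1}(\partial_vd-\mu d+d\mu)g=0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prp:constant}
Let $R=R_0[v_1,\ldots,v_m]$ and $w\in R_0$. Every rigid complex $M$ over $\hmf(R,w)$ is isomorphic to $M_0\otimes_{R_0}R$ for a complex $M_0$ over $\hmf(R_0,w)$.
\end{proposition}

\begin{proof}
First let $R=R_0[v]$. Represent $M^i$ by a factorization $X$ of finite rank and choose a homogeneous basis, so that $d_X$ is a matrix over $R_0[v]$. Since $w$ does not involve $v$, differentiating $d_X^2=w$ shows that $\partial_vd_X$ anticommutes with $d_X$. By condition (1) we have $\partial_vd_X=\mu d_X-d_X\mu$ for an even matrix $\mu$. Lemma \ref{lm:gauge}, applied to the algebra of matrices over $R_0$, gives $M^i\cong M_0^i\otimes_{R_0}R$.

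Now let $A$ be the algebra of even homotopy classes of endomorphisms of $\bigoplus_iM_0^i$. It is bounded below in $q$-degree, and the corresponding algebra for $\bigoplus_iM^i$ is $A[v]$. The coboundary of $M$ is an element $d\in A[v]$ with $d^2=0$, so $\partial_vd$ is a cochain map $M\to M[1]$. By condition (2) we have $\partial_vd=\mu d-d\mu$, where $\mu$ preserves the homological degree. A second application of Lemma \ref{lm:gauge} gives $M\cong M_0\otimes_{R_0}R$.

The groups that have to vanish for $M$ to be rigid are obtained from those of $M_0$ by tensoring with $\Q[v]$. Hence $M_0$ is rigid, and the general case follows by induction on $m$.
\end{proof}

A bounded complex of finitely generated graded free modules is {\em minimal}, if its coboundary vanishes modulo $\m$. Gaussian elimination turns any bounded complex of such modules into a homotopy equivalent minimal one.

\begin{lemma}\label{lm:retract}
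Let $S=S'[v_1,\ldots,v_m]$ and let $Y$ be a minimal complex over $S$. Assume that, in the derived category of graded $S$-modules, $Y$ is a direct summand of $G\otimes_{S'}S$, where $G$ is a bounded complex of graded free $S'$-modules. Then there is an isomorphism
\[
Y\longrightarrow \big(Y/(v_1,\ldots,v_m)\big)\otimes_{S'}S
\]
which is the identity modulo $\m$.
\end{lemma}

\begin{proof}
Both complexes are bounded and free, so there are cochain maps $\iota\colon Y\to G\otimes_{S'}S$ and $\pi\colon G\otimes_{S'}S\to Y$ with $\pi\iota$ homotopic to the identity. As $Y$ is minimal, $\pi\iota$ is the identity modulo $\m$. Let $\pi_0\colon G\to Y/(v_1,\ldots,v_m)$ be the reduction of $\pi$. Then $(\pi_0\otimes\id_S)\circ\iota$ agrees with $\pi\iota$ modulo $\m$, and it is an isomorphism by Nakayama's Lemma.
\end{proof}

\section{Generalities on $\slN$-link homology}\label{sec:link_hom}

Fix $N\geq1$. Let $\Lambda_N=\Q[u_0,\ldots,u_{N-1}]$ and $S_N=\Q[u_1,\ldots,u_{N-1}]$, where $u_k$ has degree $2(N-k)$. With $u_N=1$ we set
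\[
f(X)=\sum_{k=0}^Nu_kX^k,\hspace{1cm}W(X)=\sum_{k=0}^Nu_k\frac{X^{k+1}}{k+1}.
\]
Let $T$ be an oriented tangle diagram. Mark each edge at least once, include the endpoints among the marks, and assign a variable of degree $2$ to each mark. An arc from a mark $x$ to a mark $y$ is assigned the factorization $\Kos\big(y-x;(W(y)-W(x))/(y-x)\big)$.

At a crossing with strands running from $x_1$ to $y_2$ and from $x_2$ to $y_1$, put
\[
\ell=y_1+y_2-x_1-x_2,\hspace{1cm}p=y_1-x_1,\hspace{1cm}r=y_1-x_2,
\]
and define polynomials $\varphi$ and $c$ by
\begin{align*}
\ell\,\varphi&=W(y_2)-W(y_2-\ell),\\
pr\,c&=W(y_1)+W(x_1+x_2-y_1)-W(x_1)-W(x_2).
\end{align*}
A positive, respectively negative, crossing is assigned the complex
\begin{equation}\label{eq:crossing}
\begin{split}
&\Kos(\ell;\varphi)\otimes\big[\,\Kos(pr;c)\stackrel{\chi_+}{\longrightarrow}\Kos(p;rc)\,\big],\\
&\Kos(\ell;\varphi)\otimes\big[\,\Kos(p;rc)\stackrel{\chi_-}{\longrightarrow}\Kos(pr;c)\,\big].
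\end{split}
\end{equation}
Here $\chi_+$ fixes $e_0$ and multiplies $e_1$ by $r$, while $\chi_-$ multiplies $e_0$ by $r$ and fixes $e_1$. The term containing $\Kos(p;rc)$ is the oriented smoothing and lies in homological degree $0$. The other term is the wide edge. These complexes differ from those of \cite{KR1} by row operations, compare \cite[\S 3]{Ras}. We use the grading conventions of \cite{Ras} and leave shifts out of the notation.

The tensor product of all these pieces is denoted by $C(T)$. We regard it as a complex of factorizations over the ring obtained by adjoining the endpoint variables to $\Lambda_N$. The potential is
\begin{equation}\label{eq:tangle_pot}
w=\sum_iW(y_i)-\sum_iW(x_i),
\end{equation}
where the $x_i$ are the incoming and the $y_i$ the outgoing endpoints. Each term of $C(T)$ is a direct sum of factorizations $C(\Gamma)$, where $\Gamma$ is a resolution of $T$. If $\Gamma$ is closed, $C(\Gamma)$ is a $\Z/2$-graded complex, and we write $H(\Gamma)$ for its homology.

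We use the following results of Khovanov--Rozansky \cite{KR1}, in the equivariant form due to Krasner \cite{Kra} and Wu \cite{Wu}.

\begin{theorem}\label{thm:known}\mbox{ }
\begin{enumerate}
\item The factorizations $C(\Gamma)$ are homotopy equivalent to ones of finite rank, and do not depend on the marks. Gluing of tangles corresponds to the tensor product, and gluing on a crossingless identity tangle is isomorphic to the identity functor. Up to shifts, Reidemeister moves preserve the homotopy type of $C(T)$ as a complex over $\hmf$.
\item If $\Gamma$ is closed, $H(\Gamma)$ is a finitely generated free $\Lambda_N$-module, on which $f(x)$ acts as $0$ for each variable $x$. It is concentrated in one parity, which only depends on the number of circles left after replacing all wide edges by oriented smoothings.
\end{enumerate}
\end{theorem}

Let $D$ be a diagram of a knot $K$, with basepoint at a mark $x$. Replacing each $C(\Gamma)$ by $H(\Gamma)$ gives a cochain complex $\cC_N(D)$ over the ring
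\[
A_N=\Lambda_N[x]/(f(x))\cong S_N[x].
\]
This is a polynomial ring in $N$ variables, and $u_0,\ldots,u_{N-1}$ is a regular sequence on each non-zero $H(\Gamma)$. Hence $\cC_N(D)$ is free over $A_N$ by the Auslander--Buchsbaum formula. The {\em reduced complex}
\[
\cCr_N(D)=\cC_N(D)/x\,\cC_N(D)
\]
is a complex of finitely generated free $S_N$-modules. Its homotopy type only depends on $K$, since Reidemeister moves can be performed away from the basepoint, and we also write $\cCr_N(K)$. The homology of $\cCr_N(K)/\m$ is $\Hr_N(K)$.

\begin{lemma}\label{lm:dots}
Let $z$ and $z'$ be two variables on a knot diagram $D$. Then $z-z'$ acts null-homotopically on $\cC_N(D)$, by a homotopy which commutes with $\Lambda_N$ and with all variables.
\end{lemma}

\begin{proof}
Variables on the same edge act in the same way. At a crossing, both composites of $\chi_+$ and $\chi_-$ are multiplication by $r$. So $r=y_1-x_2$ is null-homotopic, with homotopy $\chi_-$ or $\chi_+$. Since $\ell$ acts as $0$ on each $H(\Gamma)$, the same holds for $y_2-x_1=\ell-r$. Now add these homotopies along the knot.
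\end{proof}

There is a smaller model, which is the one used in \cite{Ras}. Assume that $D$ has at least one crossing and one mark on each edge. The {\em edge ring} is the polynomial ring on the edges modulo the linear forms $\ell$ of all crossings. Let $C'(D)$ be the tensor product of the complexes in square brackets in \eqref{eq:crossing}, taken over the tensor product of $S_N$ with the edge ring. This makes sense because $c$ does not involve $u_0$. Put $\Cr(D)=C'(D)/x\,C'(D)$.

\begin{lemma}\label{lm:small}
Taking the homology of each factorization in $C'(D)$ gives $\cC_N(D)$, and taking the homology of each factorization in $\Cr(D)$ gives $\cCr_N(D)$.
\end{lemma}

\begin{proof}
Number the crossings from $1$ to $n$. As $D$ is closed and connected, $\ell_1+\cdots+\ell_n=0$ is the only linear relation between the $\ell_i$. A row operation gives
\[
\bigotimes_{i}\Kos(\ell_i;\varphi_i)\cong\Kos(0;\varphi_1)\otimes\bigotimes_{i>1}\Kos(\ell_i;\varphi_i-\varphi_1).
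\]
We have $\varphi_1=u_0+\psi$, where $\psi$ does not involve $u_0$. So $\varphi_1,\ell_2,\ldots,\ell_n$ are part of a system of polynomial generators. Removing these Koszul factors and dividing by $\varphi_1,\ell_2,\ldots,\ell_n$ is a quasi-isomorphism on each resolution, up to a fixed shift. It is $S_N[x]$-linear and commutes with the maps $\chi_\pm$. The result is $C'(D)$, which proves the first statement. The second follows because $x$ acts injectively on $C'(D)$ and on $\cC_N(D)$.
\end{proof}

The next proposition is the substitution of \cite[Prop.~3.3]{Sch}, with $\alpha$ equal to the dot at the basepoint.

\begin{proposition}\label{prp:translate}
The complex $\cC_N(D)$ is the base change of $\cCr_N(D)$ along the ring homomorphism $\tau\colon S_N\to A_N$ given by $\tau(u_k)=f^{(k)}(x)/k!$.
\end{proposition}

\begin{proof}
Write each edge variable as $x+z$. The forms $\ell$, $p$ and $r$ only involve the differences $z$. The polynomial $c$ for $W(X)$ in the old variables equals the polynomial $c$ for $W(X+x)$ in the new ones. The derivative of $W(X+x)$ is $\sum_kf^{(k)}(x)X^k/k!$, so $C'(D)$ is the base change of $\Cr(D)$ along $\tau$. Since $\tau(u_k)\equiv u_k$ modulo $x$, the ring $A_N$ is a polynomial ring in $x$ over $\tau(S_N)$. Hence the base change commutes with homology, and Lemma \ref{lm:small} applies.
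\end{proof}

\section{A normal form on the bridge sphere}\label{sec:bridge}

By a {\em plat tangle} we mean an oriented diagram consisting of $b$ unnested cups followed by a braid on $2b$ strands, or such a diagram turned upside down. It has $b$ incoming and $b$ outgoing endpoints. A knot with bridge number $b$ has a diagram which is the union of two plat tangles.

\begin{lemma}\label{lm:rigid}
If $T$ is a plat tangle, then $C(T)$ is rigid.
\end{lemma}

\begin{proof}
Write $T=\beta\circ U$, where $U$ consists of the cups and $\beta$ is the braid. Let $\Theta$ be the functor on homotopy categories of complexes given by gluing on $\beta^{-1}$. By Theorem \ref{thm:known}(1) and Reidemeister II moves, gluing on $\beta$ is inverse to $\Theta$ up to a shift, so $\Theta$ is faithful. Moreover, $\Theta(C(T))$ is homotopy equivalent to a shift of $C(U)$. As $U$ has no crossings, $C(U)$ lies in a single homological degree, and all cochain maps $C(U)\to C(U)[1]$ are $0$. This proves condition (2).

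For condition (1), let $\Gamma$ and $\Gamma'$ be resolutions of $T$, and let $\overline{\Gamma}$ be the reflection of $\Gamma$ with reversed orientation. We use the standard formula
\begin{equation}\label{eq:hom_formula}
\Hom^{\rm ev}(C(\Gamma),C(\Gamma'))\oplus\Hom^{\rm odd}(C(\Gamma),C(\Gamma'))\cong H(\overline{\Gamma}\cup\Gamma'),
\end{equation}
which holds up to a parity shift independent of $\Gamma$ and $\Gamma'$. To see it, cut $T$ into horizontal layers, the first containing the cups and each of the others one crossing. Then $C(\Gamma)$ is the tensor product of one factorization $P$ for each layer, and $P$ has finite rank over the ring of variables at the top and bottom of that layer. By \cite{CM}, tensoring with $P$ has as right adjoint tensoring with the dual of $P$, up to a parity shift given by the number of variables. Since $P$ is a product of Koszul factorizations, its dual is the factorization of the reflected and reversed layer, up to a parity shift given by the number of factors. Neither number depends on the resolution. Applying the adjunctions one layer at a time gives \eqref{eq:hom_formula}.

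All the graphs $\overline{\Gamma}\cup\Gamma'$ have the same oriented smoothing. By Theorem \ref{thm:known}(2), the groups \eqref{eq:hom_formula} therefore lie in one and the same parity. They contain the identity morphisms, so this parity is even.
\end{proof}

Now assume that $N\geq b$, and let
\[
R=\Lambda_N[x_1,\ldots,x_b,y_1,\ldots,y_b]
\]
be the ring over which the complex of a plat tangle is defined. Let $I\subset R$ be the ideal generated by the $x_i$ and $y_i$.

\begin{lemma}\label{lm:normal_form}
There are homogeneous elements $\rho_0,\ldots,\rho_{b-1}\in R$ with $\rho_j\equiv u_j$ modulo $I$, such that the subring
\[
R_0=\Q[x_1,\ldots,x_b,y_1,\ldots,y_b,\rho_0,\ldots,\rho_{b-1}]
\]
contains the potential $w$ of \eqref{eq:tangle_pot}, and $R$ is the polynomial ring $R_0[u_b,\ldots,u_{N-1}]$.
\end{lemma}

\begin{proof}
We have $w=\sum_{k=0}^Nu_kJ_k$, where
\[
J_k=\frac{1}{k+1}\sum_{i=1}^b\big(y_i^{k+1}-x_i^{k+1}\big).
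\]
Every power sum in $b$ variables is a polynomial in the first $b$ power sums. So for $k\geq b$ we can write $J_k=\sum_{j=0}^{b-1}\phi_{kj}J_j$, where $\phi_{kj}$ is a homogeneous polynomial in the $x_i$ and $y_i$ of degree $2(k-j)>0$. In particular, $\phi_{kj}\in I$. Recall that $u_N=1$, and define
\[
\rho_j=u_j+\sum_{k=b}^N\phi_{kj}u_k.
\]
Then $w=\sum_{j=0}^{b-1}\rho_jJ_j$, and replacing the $u_j$ with $j<b$ by the $\rho_j$ is an invertible change of variables.
\end{proof}

We can now show that the higher coefficients of the potential do not enter the reduced complex. Write $S'=\Q[u_1,\ldots,u_{b-1}]\subset S_N$.

\begin{proposition}\label{prp:fixed_N}
Let $K$ be a knot with bridge number $b\leq N$, and let $Y$ be a minimal complex homotopy equivalent to $\cCr_N(K)$. Then there is an isomorphism
\[
Y\longrightarrow\big(Y/(u_b,\ldots,u_{N-1})\big)\otimes_{S'}S_N
\]
which is the identity modulo $\m$.
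\end{proposition}

\begin{proof}
Let $D=T\cup T'$ be a diagram of $K$, where $T$ and $T'$ are plat tangles with $2b$ endpoints, and put the basepoint at $x_1$. The complexes $C(T)$ and $C(T')$ are defined over $R$, with potentials $w$ and $-w$. By Lemma \ref{lm:rigid}, Lemma \ref{lm:normal_form} and Proposition \ref{prp:constant}, both are base changes of complexes over $R_0$. Taking their tensor product, and then the homology of each factorization, we get an isomorphism of complexes of $R$-modules
\[
\cC_N(D)\cong\cC_0\otimes_{R_0}R,
\]
where $\cC_0$ is a bounded complex of finitely generated graded $R_0$-modules. Choose a finite graded free resolution $F_0\to\cC_0$. Then $F=F_0\otimes_{R_0}R$ is a free resolution of $\cC_N(D)$.

We describe $F/IF$ in two ways. Since $\rho_j\equiv u_j$ modulo $I$, we have
\begin{equation}\label{eq:extended}
F/IF\cong G\otimes_{S'}S_N
\end{equation}
as complexes of $S_N$-modules. Here $G$ is the quotient of $F_0$ by the $x_i$ and $y_i$. It is a bounded complex of free $\Q[\rho_0,\ldots,\rho_{b-1}]$-modules, and hence of free $S'$-modules, where $u_j$ acts as $\rho_j$.

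On the other hand, $I$ is generated by the regular sequence
\[
x_1,\hspace{0.4cm}x_2-x_1,\ldots,x_b-x_1,\hspace{0.4cm}y_1-x_1,\ldots,y_b-x_1.
\]
So $F/IF$ is quasi-isomorphic over $R$ to the iterated mapping cone of these elements on $\cC_N(D)$. By Lemma \ref{lm:dots}, all of them except $x_1$ act null-homotopically, by $R$-linear homotopies. These homotopies extend to the mapping cones. The cone of a null-homotopic endomorphism of a complex is the direct sum of that complex and a shift of it. Therefore the iterated cone has $\Cone(x_1\colon\cC_N(D)\to\cC_N(D))$ as a direct summand. Since $x_1$ acts injectively, this summand is quasi-isomorphic to $\cCr_N(D)$.

Restricting scalars to $S_N$, we see that $Y$ is a direct summand of \eqref{eq:extended} in the derived category. The result follows from Lemma \ref{lm:retract}.
\end{proof}

\section{Comparison with HOMFLY-PT homology}\label{sec:homfly}

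Proposition \ref{prp:fixed_N} concerns one value of $N$ at a time. To compare different values we change diagrams, and let $D$ be a closed braid diagram of $K$ with at least one crossing.

Consider the complex $\Cr(D)$ of Section \ref{sec:link_hom}. It has a {\em horizontal} grading, in which the generator $e_1$ of each Koszul factor has degree $-1$ and $e_0$ has degree $0$. The differential of the factorizations is $d_++d_-$. The part $d_+$ comes from the entries $p$ and $pr$, and raises the horizontal degree by $1$. The part $d_-$ comes from the entries $rc$ and $c$, and lowers it by $1$. We write $d_v$ for the differential given by the maps $\chi_\pm$, with signs chosen so that it anticommutes with $d_\pm$.

Since $c$ is linear in $W$, we have $\Cr(D)=\Cr_0\otimes S_N$ and
\[
d_-=\sum_{k=1}^Nu_kd_k,
\]
where $\Cr_0$, $d_+$, $d_v$ and the $d_k$ do not depend on $N$. Let $E$ be the homology of $(\Cr_0,d_+)$. The operators $d_v,d_1,d_2,\ldots$ induce anticommuting differentials on $E$. There is a triple grading by $q$, $a$ and the homological degree, in which $d_v$ has degree $(0,0,1)$ and $d_k$ has degree $(2k,-2,1)$. The $q$-degree in $\slN$-homology is $q+Na$. We need two facts from \cite{Ras}.

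\begin{enumerate}
\item[(R1)] The homology of $(E,d_v)$ is $\Hr(K)$, and it is finite dimensional.
\item[(R2)] For each $N\geq1$, the homology of $(E,d_N)$ is concentrated in a single horizontal degree.
\end{enumerate}

The first is the definition of $\Hr(K)$ together with its finiteness for knots. The second is the main step in the construction of the spectral sequence in \cite[\S 5]{Ras}.

\begin{proposition}\label{prp:universal}
Give $u_k$ the $q$-degree $-2k$ and the $a$-degree $2$. There is a differential $\delta$ of degree $(0,0,1)$ on $\Hr(K)\otimes\Q[u_1,u_2,\ldots]$, which is linear over the polynomial ring, involves only finitely many variables, and vanishes when all variables are set to $0$. For every $N\geq1$, setting $u_N=1$ and $u_k=0$ for $k>N$ gives a complex homotopy equivalent to $\cCr_N(K)$.
\end{proposition}

\begin{proof}
Fix $N$ for the moment. In each degree $q+Na$, the space $E\otimes S_N$ is finite dimensional. Filter it by powers of $\m$. On the associated graded space $d_-$ becomes $d_N$, so by (R2) the homology $H(E\otimes S_N,d_-)$ is concentrated in a single horizontal degree $h_0$. This has two consequences.

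First, the spectral sequence of the double complex $(\Cr(D),d_+,d_-)$ collapses at its second page, and there are no extensions. By Lemma \ref{lm:small} we get
\[
\cCr_N(D)\cong\big(H(E\otimes S_N,d_-),d_v\big).
\]
Second, let $Z\subset E\otimes S_N$ consist of everything in horizontal degree greater than $h_0$, together with the kernel of $d_-$ in degree $h_0$. It is a subcomplex for $d_v+d_-$. Both the inclusion of $Z$ and the projection $Z\to H(E\otimes S_N,d_-)$ are quasi-isomorphisms. As we are dealing with bounded complexes of free $S_N$-modules, $\cCr_N(D)$ is homotopy equivalent to $(E\otimes S_N,d_v+d_-)$.

By (R1) we can choose a homogeneous strong deformation retraction of $(E,d_v)$ onto $\Hr(K)$, with inclusion $\iota$, projection $\pi$, and homotopy $\eta$ satisfying $\iota\pi-\id=d_v\eta+\eta d_v$. These maps do not depend on $N$. The operator $\eta d_-$ is nilpotent because it lowers the horizontal degree. By the homological perturbation lemma, $(E\otimes S_N,d_v+d_-)$ is homotopy equivalent to $\Hr(K)\otimes S_N$ with differential $\sum_{n\geq0}\pi d_-(\eta d_-)^n\iota$. This is the required specialization of
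\[
\delta=\sum_{n\geq1}\ \sum_{k_1,\ldots,k_n\geq1}u_{k_1}\cdots u_{k_n}\ \pi\,d_{k_1}\eta\,d_{k_2}\cdots\eta\,d_{k_n}\iota.
\]
The coefficient of $u_{k_1}\cdots u_{k_n}$ raises the $q$-degree by $2(k_1+\cdots+k_n)$. Since $\Hr(K)$ is finite dimensional, only finitely many coefficients are non-zero. For large $N$ the specialization does not change $\delta$, so $\delta^2=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second_main}]
Choose $M\geq b$ such that $\delta$ only involves $u_1,\ldots,u_{M-1}$. Then $Y=(\Hr(K)\otimes S_M,\delta)$, graded by $q+Ma$, is a minimal complex homotopy equivalent to $\cCr_M(K)$. Define
\[
\U(K)=Y/(u_b,\ldots,u_{M-1}).
\]
Proposition \ref{prp:fixed_N} gives an isomorphism $g\colon Y\to\U(K)\otimes_{S'}S_M$ which preserves $q+Ma$ and is the identity modulo $\m$.

Both complexes are graded by $q$ and $a$ separately. Let $g_0$ be the homogeneous component of $g$ of $a$-degree $0$. It is a cochain map and is still the identity modulo $\m$. So $g_0$ is an isomorphism preserving all three gradings. After adjoining the variables $u_k$ with $k\geq M$, it identifies the complex of Proposition \ref{prp:universal} with $\U(K)\otimes\Q[u_b,u_{b+1},\ldots]$. For any $N\geq1$ we can now set $u_N=1$ and $u_k=0$ for $k>N$ on both sides. This respects the grading $q+Na$, and the result follows from Proposition \ref{prp:universal}.
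\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first_main}(1)]
By Theorem \ref{thm:second_main}, $\Hr_N(K)$ is the homology of the base change of $\U(K)$ that sends $u_k$ to the coefficient of $X^k$ in $X^N$. If $N\geq b$, all of $u_1,\ldots,u_{b-1}$ are sent to $0$, and the differential vanishes.
\end{proof}

\section{Concordance invariants}\label{sec:concordance}

Let $g\in\C[X]$ be a monic polynomial of degree $N\geq2$ with distinct roots, and let $\alpha$ be one of them. Consider the base change $A_N\to\C[h]$, with $h$ of degree $2$, which sends $f(X)$ to $h^Ng(X/h)$ and $x$ to $\alpha h$. By \cite[\S 2]{LL}, the homology of $\cC_N(D)\otimes_{A_N}\C[h]$ has rank $1$ over $\C[h]$. Normalize the grading so that the unknot has its generator in degree $0$, and let $(N-1)s_{g,\alpha}(K)$ be the $q$-degree of a generator modulo torsion. Up to a constant factor, $s_{g,\alpha}$ is the reduced invariant of Lewark--Lobb, which is a concordance homomorphism \cite[\S 2]{LL}. For $g=X^N-1$ it is the usual $\slN$-$s$-invariant.

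By Proposition \ref{prp:translate} and Theorem \ref{thm:second_main}, $s_{g,\alpha}(K)$ is computed by the base change of $\U(K)$ given by
\begin{equation}\label{eq:jet}
u_k\longmapsto\frac{g^{(k)}(\alpha)}{k!}\,h^{N-k},\hspace{1cm}1\leq k\leq b-1.
\end{equation}
So for fixed $N$ it only depends on the first $b-1$ derivatives of $g$ at $\alpha$.

\begin{corollary}\label{cor:s_inv}
Let $K$ be concordant to a knot with bridge number at most $b$, where $b\geq2$.
\begin{enumerate}
\item The number $s_{X^N-X,0}(K)$ is the same for all $N\geq b$.
\item If $b=3$ and $g$ has degree $N\geq3$, then
\[
s_{g,\alpha}(K)=\left\{
\begin{array}{ll}
s_{X^N-X,0}(K)&\mbox{if }g''(\alpha)=0,\\
s_{X^N-1,1}(K)&\mbox{if }g''(\alpha)\neq0.
\end{array}\right.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $K$ itself has bridge number at most $b$, and regard $\U(K)$ as a complex over $\Q[u_1,\ldots,u_{b-1}]$.

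(1) Let $\U_1=\U(K)/(u_2,\ldots,u_{b-1})$, a complex over $\Q[u_1]$. Setting $u_1=1$ in $\U_1$ computes $\Hr_1(K)$, which is $\Q$ in degree $0$. So the homology of $\U_1$ has rank $1$, and its generator modulo torsion has degree $(q,a)=(-j,j)$ for some $j$. For $g=X^N-X$, $\alpha=0$ and $N\geq b$, the base change \eqref{eq:jet} factors through $\U_1$ and sends $u_1$ to $-h^{N-1}$. This map $\Q[u_1]\to\C[h]$ is flat. The generator therefore has degree $-j+Nj$, and $s_{X^N-X,0}(K)=j$.

(2) The base change has the form $u_1\mapsto c_1h^{N-1}$, $u_2\mapsto c_2h^{N-2}$, with $c_1=g'(\alpha)\neq0$ and $c_2=g''(\alpha)/2$. Let $\lambda,\mu\in\C^\times$. Multiplying $\Hr^{i,j,J}(K)$ by $\lambda^i\mu^j$ gives a graded isomorphism between the complexes for $(c_1,c_2)$ and for $(\lambda^2\mu^{-2}c_1,\lambda^4\mu^{-2}c_2)$. Under this action there are two orbits with $c_1\neq0$, distinguished by whether $c_2=0$. They contain the pairs coming from $(X^N-X,0)$ and $(X^N-1,1)$, respectively.
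\end{proof}

\begin{example}
The knot $10_{125}$ is a three-strand pretzel knot, so its bridge number is at most $3$. Lewark--Lobb \cite[\S 1.2]{LL} show that its invariants for $(X^2-X,0)$, $(X^5-X,0)$ and $(X^5-1,1)$ are pairwise different. So for $b=3$ the range in Corollary \ref{cor:s_inv}(1) cannot be enlarged, and the two values in (2) can be distinct.
\end{example}

\section{Positive braids with a full twist}\label{sec:sharp}

It remains to show that the bound is attained. In this section we take $f(X)=X^N$ and use Soergel bimodules on $n\geq2$ strands, viewed as modules over $\Q[x_1,\ldots,x_n,y_1,\ldots,y_n]$.

For a positive braid $\beta$, let $F(\beta)$ be its Rouquier complex, normalized so that the resolution with a wide edge at every crossing is in degree $0$. Let $\Delta$ be the half twist, and let
\[
B=\Q[x_1,\ldots,x_n,y_1,\ldots,y_n]/\big(e_k(y)-e_k(x)\mid 1\leq k\leq n\big)
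\]
be the indecomposable bimodule of the longest permutation, where $e_k$ now denotes the elementary symmetric polynomial. The following facts are standard, see \cite{EW}.

\begin{enumerate}
\item[(S1)] The tensor product of $B$ with any Soergel bimodule, on either side, is a direct sum of shifts of $B$.
\item[(S2)] For positive $\beta$, the complex $B\otimes F(\beta)$ is homotopy equivalent to one shifted copy of $B$ in homological degree $0$.
\item[(S3)] $F(\Delta)$ is homotopy equivalent to a complex in non-negative degrees whose term in degree $0$ is a shift of $B$.
\end{enumerate}

The complex $C(\beta)$ is obtained from $F(\beta)$ by applying the stabilization functor, which turns modules annihilated by $w$ into matrix factorizations of $w$, see \cite{Bec}. For a Soergel bimodule $V$, let $\Phi_N(V)$ be obtained by stabilizing, setting $y_i=x_i$, taking homology, and dividing by $x_1$. This is an additive functor to finite dimensional graded vector spaces. If $\beta$ has $m$ crossings and closes to a knot $K$, then $\Hr_N(K)$ is the homology of $\Phi_N(F(\beta))$, with degree $0$ corresponding to homological degree $-m$.

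\begin{lemma}\label{lm:flag}
We have $\Phi_N(B)\neq0$ if and only if $N\geq n$.
\end{lemma}

\begin{proof}
The stabilization of $B$ is a product of Koszul factorizations $\Kos(e_k(y)-e_k(x);g_k)$. At $y=x$, the polynomial $g_k$ is the derivative of $\sum_ix_i^{N+1}/(N+1)$ with respect to $e_k$. Up to sign, this is the complete symmetric polynomial $h_{N+1-k}(x)$. After setting $y=x$ we thus have the Koszul complex of $h_N,\ldots,h_{N+1-n}$. If $N<n$, this sequence contains $h_0=1$, and the complex is acyclic. If $N\geq n$, it is a regular sequence of elements of positive degree. The homology is then a non-zero graded quotient of $\Q[x_1,\ldots,x_n]$, and it stays non-zero modulo $x_1$.
\end{proof}

\begin{proposition}\label{prp:extreme}
Let $K$ be a knot which is the closure of $\beta=\Delta^2\gamma$, where $\gamma$ is a positive braid on $n$ strands, and let $m$ be the number of crossings of $\beta$. Then $\Hr_N(K)$ is non-zero in homological degree $-m$ if and only if $N\geq n$.
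\end{proposition}

\begin{proof}
In $F(\Delta)\otimes F(\Delta)\otimes F(\gamma)$, replace both copies of $F(\Delta)$ by the complex from (S3). Every summand in degree $0$ or $1$ then has a tensor factor $B$. By (S1), the terms in these two degrees are direct sums of shifts of $B$. Use Gaussian elimination to cancel all isomorphisms between summands of these two terms, and call the result $G$. We have $G^0\neq0$, for otherwise $B\otimes G$ would vanish in degree $0$, contradicting (S2).

If $N<n$, then $\Phi_N(G^0)=0$ by Lemma \ref{lm:flag}, and there is no homology in this degree.

Now let $N\geq n$. The endomorphisms of $B$ are given by multiplication with polynomials. As no entry of the differential $G^0\to G^1$ is an isomorphism, each entry is $0$ or has positive degree. Such an entry annihilates the top degree part of the finite dimensional space $\Phi_N(B)$, which is non-zero by Lemma \ref{lm:flag}. So $\Phi_N(G^0)\to\Phi_N(G^1)$ has a non-zero kernel. Since $G$ vanishes in negative degrees, this kernel is the homology in question.
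\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first_main}(2)]
The case $n=1$ is trivial, so let $n\geq2$. Part (1) and Proposition \ref{prp:extreme}, applied with $N$ large, show that $\Hr(K)$ is non-zero in homological degree $-m$. For $N<n$, the group $\Hr_N(K)$ vanishes in this degree. By Proposition \ref{prp:universal} it is the homology of a differential on $\Hr(K)$, which must then be non-zero. Hence $\dim\Hr_N(K)<\dim\Hr(K)$ for all $N<n$. By part (1) this forces $b\geq n$, and $b\leq n$ holds for the closure of any $n$-strand braid.
\end{proof}

Theorem \ref{thm:first_main} has a counterpart for the knot group. The dimension of an irreducible representation that sends meridians to pseudo-reflections is at most the number of meridians needed to generate the group, compare \cite{Cor}. This number, the meridional rank, is at most the bridge number, and equality is a well-known conjecture. Our proof uses a bridge sphere, and does not answer the following.

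\begin{question}
Does Theorem \ref{thm:first_main}(1) hold for all $N$ greater than or equal to the meridional rank of $K$?
\end{question}

\end{document}
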